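\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}
\def\E{\mathbb E}\def\P{\mathbb P}\def\W{\mathbb W}
\def\d{\mathrm d}\def\e{\mathrm e}\def\vv{\varepsilon}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\title{\bf Propagation of Chaos in Total Variation for Mean Field Diffusions with Integrable Interaction Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove propagation of chaos in total variation, on every finite time interval, for Brownian particles on the torus that interact through an arbitrary kernel $K\in L^1$ with divergence bounded from below. No symmetry, potential structure or smallness is required. The rate is algebraic if $K\in L^p$ for some $p>1$, and the convergence is uniform in time if $K$ is divergence free. For $p>1$, Bresch, Jabin and Soler had proved convergence for a short time and conjectured that large times could be reached. The result fails for kernels that are only finite measures. The proof combines the Duhamel formula for the decoupled semigroup with an occupation estimate obtained by deleting one particle. The same estimate shows that point vortices of both signs converge to Yudovich solutions of the Euler equation when the viscosity satisfies $N^{-1}\log N\ll\sigma_N\ll1$.
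\end{abstract}

\section{Introduction}

Let $\T^d=\R^d/\Z^d$ with $d\ge2$. We write $|x-y|$ for the distance on $\T^d$ and $\|\cdot\|_p$ for the norm of $L^p(\T^d)$, and we identify a measure with its density when it has one. For probability measures $\mu,\nu$ on $(\T^d)^k$, put
$$\|\mu-\nu\|_{var}=\sup_{|\Phi|\le1}|\mu(\Phi)-\nu(\Phi)|,\qquad
\widetilde\W_1(\mu,\nu)=\inf_\pi\int\sum_{i=1}^k|x^i-y^i|\,\pi(\d x,\d y),$$
where $\pi$ runs over the couplings of $\mu$ and $\nu$. The supremum may be restricted to smooth $\Phi$, so the total variation distance is lower semicontinuous under weak convergence.

Given $K:\T^d\to\R^d$, $\sigma>0$ and independent Brownian motions $W^i$, consider the particle system
\begin{equation}\label{PS}
\d X^i_t=\frac1N\sum_{j\ne i}K(X^i_t-X^j_t)\,\d t+\sqrt{2\sigma}\,\d W^i_t,\qquad1\le i\le N,
\end{equation}
and the mean field equation
\begin{equation}\label{MF}
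\partial_tf+\dv\big(f\,(K*f)\big)=\sigma\Delta f .
\end{equation}
Let $F^N_t$ be the law of the $N$ particles, which we take to be exchangeable, and let $F^{N,k}_t$ be the law of the first $k$. Propagation of chaos is the convergence $F_t^{N,k}\to f_t^{\otimes k}$ for each fixed $k$. For bounded $f$, the drift $K*f$ is bounded as soon as $K\in L^1$, and a lower bound on $\dv K$ keeps $f$ bounded. The question studied here is whether these two conditions also suffice for propagation of chaos.

We first review what is known. Lipschitz kernels are classical \cite{Sz}. Among singular kernels, the best understood ones have a special form. The Biot--Savart kernel was treated in \cite{Os,FHM}. The relative entropy method of \cite{JW} covers kernels with $K,\dv K\in W^{-1,\infty}$; see \cite{GLM} for estimates uniform in time. Coulomb and Riesz kernels are handled in \cite{Se,BJW,CRS,LL}, where the potential is used in an essential way. For kernels in $L^p$ with $p>d$, no structure is needed, since the noise dominates the drift at small scales \cite{To,HRZ,CRT}.

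For general kernels far below this range, two results are closest to ours. Bresch, Jabin and Soler \cite{BJS} assume
\begin{equation}\label{BJSc}
K\in L^p(\T^d)\ \text{ for some }p>1,\qquad(\dv K)^-\in L^\infty(\T^d),
\end{equation}
and prove weak convergence of the marginals up to a short time $T^*$, which depends on $K$ and on the initial data. They conjecture that, for first order systems such as \eqref{PS}, large time results can be obtained. Bresch, Duerinckx and Jabin \cite{BDJ} reach every time up to which $f$ stays regular. They allow $\sigma=0$ and impose no sign on the divergence, but they need square integrability: the even part of $K$ is in $L^2$, and the odd part $K_{o}$ satisfies $|x|K_o,\ \dv K_o\in L^2$. For a divergence free kernel of size $|x|^{-a}$, this means $a<d/2$ in the even case and $a<(d/2+1)\wedge d$ in the odd case. The recent advances \cite{DJ,FW,JiW,NN} beyond square integrable forces are devoted to second order dynamics. As far as we know, propagation of chaos under \eqref{BJSc} has remained open after the time $T^*$, even for divergence free $K$ and independent initial positions. We know of no result for general $K\in L^1$ on any time interval.

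Our starting point is an idea of Huang, Yang and Yuan \cite{HYY}. Let $P_{s,t}$ be the semigroup of the decoupled diffusion with drift $K*f_t$, and let
$$B^i_s=\frac1N\sum_{j\ne i}K(X^i_s-X^j_s)-(K*f_s)(X^i_s).$$
They use the Duhamel formula
\begin{equation}\label{DU}
F^{N,k}_t(\Phi)-F^{N,k}_0\big(P_{0,t}^{\otimes k}\Phi\big)=\sum_{i=1}^k\int_0^t\E\Big[B^i_s\cdot\big(\nabla_iP^{\otimes k}_{s,t}\Phi\big)(X^1_s,\dots,X^k_s)\Big]\d s
\end{equation}
together with a gradient estimate for $P_{s,t}$. This bounds the total variation distance by the \emph{first} moment of $B^1_s$, which they estimate by coupling for Lipschitz interactions.

A first moment is the right quantity for an $L^1$ kernel, but we cannot estimate it. Indeed it involves $\E|K(X^1_s-X^2_s)|$, and the maximum principle only gives $F^N_s\le C^N$. We get around this in two steps. Since $\Phi$ is bounded, \eqref{DU} can be stopped, and then only the truncated expectation $\E[1\wedge\int_0^t(t-s)^{-1/2}|B^1_s|\d s]$ is needed. For truncated expectations we prove an estimate of Krylov type, which for divergence free $K$ reads
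$$\E\Big[1\wedge\int_0^th_s(X^1_s,\dots,X^N_s)\,\d s\Big]\le C\int_0^t\E\,\|h_s(Y_s,\cdot)\|_1\,\d s+o(1).$$
Here $h\ge0$ is arbitrary and $Y$ is the system with the last particle deleted. On the right hand side the kernel appears only through $\|K*(\mu_s-f_s)\|_1$, where $\mu_s$ is the empirical measure of $Y_s$. A second use of the Duhamel formula, now for $\mu_s$, closes a linear inequality.

The outcome is that, for every $K\in L^1$ with $(\dv K)^-\in L^\infty$ and every $T>0$,
$$\|F^{N,k}_t-f_t^{\otimes k}\|_{var}\le C_T\,k\Big(\vv_N(K)+\frac{\widetilde\W_1(F^N_0,f_0^{\otimes N})}{N\sqrt{t\wedge1}}\Big),\qquad0<t\le T,$$
where $\vv_N(K)\to0$ is explicit. This removes the time restriction of \cite{BJS}, includes the endpoint $p=1$, and gives a rate in a strong distance. For divergence free power laws it covers all $a<d$, whatever the parity. Two restrictions should be kept in mind. Our initial laws have bounded conditional densities, which includes independent positions with a bounded density but is narrower than the class in \cite{BJS}. Also, since \eqref{PS} is not known to have a unique solution for such kernels, we treat all solutions obtained by regularizing $K$.

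Section 2 contains the general occupation estimate. It is applied to \eqref{PS} at fixed temperature in Section 3, and to point vortices with vanishing viscosity in Section 4. Auxiliary lemmas are proved in the Appendix.

\section{A general result on the occupation time of a tagged particle}

In this section $K$ is smooth, $2\le n\le N$, and $m_1,\dots,m_n\in[-1,1]$ are deterministic weights. We call
\begin{equation}\label{nsys}
\d X^i_t=\frac1N\sum_{j\le n,\ j\ne i}m_jK(X^i_t-X^j_t)\,\d t+\sqrt{2\sigma}\,\d W^i_t,\qquad1\le i\le n,
\end{equation}
the \emph{$n$-system}. The normalization is $1/N$ for every $n$. Let $X=(X^1,\dots,X^n)$ solve \eqref{nsys}, and let $Y$ be the $(n-1)$-system started from $(X^1_0,\dots,X^{n-1}_0)$. Denote the density of $Y_s$ by $G_s$. Points of $(\T^d)^n$ are written $(y,x)$, with $y\in(\T^d)^{n-1}$ and $x\in\T^d$.

\begin{thm}\label{T1}
Let $\beta\ge0$ and $\Lambda\ge1$. Assume that
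\begin{enumerate}
\item[(i)] $m_j\dv K\ge-\beta$ on $\T^d$ for every $j\le n$;
\item[(ii)] $X_0$ has a density $F_0$ with $F_0(y,x)\le\Lambda G_0(y)$, and $G_0\le\Lambda^{n-1}$.
\end{enumerate}
Let $K_1$ be any smooth vector field on $\T^d$, let $\gamma\ge0$, and set
$$q(y,x)=\frac{m_n}N\sum_{j<n}(\dv K_1)(y^j-x).$$
Then for every $t>0$ and every measurable $h:[0,t]\times(\T^d)^n\to[0,\infty)$,
\begin{equation}\label{OCC}
\begin{split}
&\E\Big[1\wedge\int_0^th_s(X_s)\,\d s\Big]\\
&\le6\Lambda\e^{(2\beta+\gamma)t}\bigg\{\int_0^t\E\|h_s(Y_s,\cdot)\|_1\,\d s+\int_0^t\E\big\|(q(Y_s,\cdot)-\gamma)^+\big\|_1\,\d s\\
&\hspace{3.3cm}+\|K-K_1\|_1\sqrt{\frac{t(\log\Lambda+\beta t)}\sigma}+\frac{t\,\|K_1\|_2^2}{\sigma N}\bigg\}.
\end{split}
\end{equation}
\end{thm}

\begin{rem}\rm
(1) The function $h$ may depend on all the other particles, and only its $L^1$ norm in the tagged variable is used. The last two terms of \eqref{OCC} measure the effect of the tagged particle on the others. If $\dv K_1=0$, we take $\gamma=0$ and the term containing $q$ disappears.

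(2) Deleting one particle is the cavity method of statistical mechanics. For singular diffusions, the closest precedent is the partial Girsanov transform of \cite{JTT,To}, which decouples finitely many particles and needs a drift of finite energy. We replace this requirement, for the part $K-K_1$, by an integration by parts against the Fisher information. The Fisher information bound is used in the spirit of \cite{FHM}. Bounded solutions of the backward $N$-particle equation are the basic tool of \cite{BDJ}, where they are analysed through a correlation hierarchy.
\end{rem}

\begin{proof}
(1) \emph{A priori bounds.} By (i), the divergence of the full drift of $X$, and that of $Y$, is at least $-\beta n$. By (ii) and the maximum principle, the densities of $X_s$ and $Y_s$ are bounded on $[0,t]$. For $s>0$ the function $G_s$ is smooth and positive, and
$$\frac{\d}{\d s}\int G_s\log G_s\le-\sigma I_s+\beta n,\qquad I_s:=\sum_{j<n}\int\frac{|\nabla_jG_s|^2}{G_s}.$$
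The entropy is nonnegative, because the torus has volume one, and initially it is at most $n\log\Lambda$. Hence $\sigma\int_0^tI_s\,\d s\le N(\log\Lambda+\beta t)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{FI}
\int_0^t\frac1N\sum_{j<n}\|\nabla_jG_s\|_{L^1}\,\d s\le\int_0^t\sqrt{I_s/N}\,\d s\le\sqrt{\frac{t(\log\Lambda+\beta t)}\sigma}.
\end{equation}
Since the densities are bounded, monotone convergence and approximation in $L^1$ reduce the theorem to smooth $h$.

(2) \emph{The backward equation.} Let $L_n$ and $L_{n-1}$ be the generators of $X$ and $Y$. Then
\begin{equation}\label{gen}
L_n=L_{n-1}+\sigma\Delta_x+b(y,x)\cdot\nabla_x+\frac{m_n}N\sum_{j<n}K(y^j-x)\cdot\nabla_j,
\end{equation}
where $b(y,x)=N^{-1}\sum_{j<n}m_jK(x-y^j)$. Define
$$u_s(y,x)=1-\E\Big[\exp\Big(-\int_s^th_r(X_r)\,\d r\Big)\,\Big|\,X_s=(y,x)\Big].$$
By the Feynman--Kac formula, $u$ is smooth, $0\le u\le1$, $u_t=0$ and $(\partial_s+L_n)u=-h(1-u)$. Put $\varphi=(u+u^2)/2$. Then
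\begin{equation}\label{phi}
\frac u2\le\varphi\le1,\qquad|\nabla\varphi|\le\frac32|\nabla u|,\qquad(\partial_s+L_n)\varphi\ge-\frac32h+\sigma|\nabla u|^2,
\end{equation}
where $\nabla$ is the gradient in all the variables.

(3) \emph{Integration against the deleted system.} Write $\langle\psi\rangle=\iint\psi(y,x)G_s(y)\,\d x\,\d y$, and let $A(s)=\langle\varphi_s\rangle$ and $D(s)=\langle|\nabla u_s|^2\rangle$. The forward equation for $G$ and \eqref{gen} give, for $s>0$,
\begin{equation}\label{Ap}
A'(s)=\big\langle(\partial_s+L_n)\varphi\big\rangle-\langle b\cdot\nabla_x\varphi\rangle-\frac{m_n}N\sum_{j<n}\big\langle K(y^j-x)\cdot\nabla_j\varphi\big\rangle .
\end{equation}
The term $\sigma\Delta_x\varphi$ has dropped out because the weight does not depend on $x$. For the same reason, and by (i),
$$-\langle b\cdot\nabla_x\varphi\rangle=\langle\varphi\dv_xb\rangle\ge-\beta A .$$
In the last term of \eqref{Ap}, write $K=K_1+K_2$. For $K_1$, the Cauchy--Schwarz inequality and \eqref{phi} yield
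$$\Big|\frac{m_n}N\sum_{j<n}\big\langle K_1(y^j-x)\cdot\nabla_j\varphi\big\rangle\Big|\le\frac{3\|K_1\|_2}{2\sqrt N}\sqrt D\le\sigma D+\frac{\|K_1\|_2^2}{\sigma N}.$$
For $K_2$, we integrate by parts in $y^j$ and use $\dv K_2=\dv K-\dv K_1$:
\begin{align*}
&-\frac{m_n}N\sum_{j<n}\big\langle K_2(y^j-x)\cdot\nabla_j\varphi\big\rangle\\
&=\frac{m_n}N\sum_{j<n}\big\langle\varphi\,(\dv K)(y^j-x)\big\rangle-\langle\varphi q\rangle+\frac{m_n}N\sum_{j<n}\iint\varphi\,K_2(y^j-x)\cdot\nabla_jG_s\,\d x\,\d y\\
&\ge-(\beta+\gamma)A-\big\langle(q-\gamma)^+\big\rangle-\frac{\|K_2\|_1}N\sum_{j<n}\|\nabla_jG_s\|_{L^1}.
\end{align*}
Here we used (i) and $0\le\varphi\le1$, and in the last integral we integrated first in $x$. Insert these bounds and \eqref{phi} in \eqref{Ap}. The terms $\sigma D$ cancel, and we obtain $A'+(2\beta+\gamma)A\ge-R$ with
$$R(s)=\frac32\langle h_s\rangle+\big\langle(q-\gamma)^+\big\rangle+\frac{\|K_2\|_1}N\sum_{j<n}\|\nabla_jG_s\|_{L^1}+\frac{\|K_1\|_2^2}{\sigma N}.$$
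Since $A(t)=0$, it follows that $A(0)\le\e^{(2\beta+\gamma)t}\int_0^tR(s)\,\d s$.

(4) \emph{Conclusion.} We have $1\wedge z\le2(1-\e^{-z})$ for $z\ge0$. By (ii) and \eqref{phi},
$$\E\Big[1\wedge\int_0^th_s(X_s)\,\d s\Big]\le2\,\E u_0(X_0)\le2\Lambda\iint u_0G_0\,\d x\,\d y\le4\Lambda A(0).$$
Together with \eqref{FI}, this proves \eqref{OCC}.
\end{proof}

\section{Application in the fixed temperature case}

Fix $\sigma>0$. We study \eqref{PS} and \eqref{MF} under the following assumptions.

\begin{enumerate}
\item[{\bf(A1)}] $K\in L^1(\T^d;\R^d)$, and $\dv K\ge-\beta$ in the sense of distributions for some $\beta\ge0$.
\item[{\bf(A2)}] $f_0$ and $F^N_0$ are probability densities, $F_0^N$ is exchangeable, and for some $\Lambda\ge1$,
$$f_0\le\Lambda,\qquad F^N_0(x^1,\dots,x^N)\le\Lambda F_0^{N,N-1}(x^1,\dots,x^{N-1}).$$
\end{enumerate}

Since $\dv K$ has mean zero, it is a measure of total mass at most $2\beta$, and $\beta=0$ means that $K$ is divergence free. By exchangeability and integration, {\bf(A2)} gives $F_0^{N,n}\le\Lambda F_0^{N,n-1}\le\Lambda^n$ for every $n\le N$. It holds for $F^N_0=f_0^{\otimes N}$ with $f_0$ bounded. By Lemma \ref{LA}, \eqref{MF} has a unique solution that is bounded on finite time intervals.

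We call $(F^N_t)_{t\ge0}$ an \emph{approximable solution} of \eqref{PS} if there are smooth kernels $K^l\to K$ in $L^1$, with $\dv K^l\ge-\beta$, such that the time-$t$ laws of the corresponding systems started from $F_0^N$ converge weakly to $F^N_t$ for every $t$. Such solutions exist, and they solve the forward equation of \eqref{PS}; see Lemma \ref{LB}. If $K$ is locally Lipschitz away from the origin and the particles do not collide, then mollifying $K$ shows that the usual strong solution is approximable.

The rate is expressed through
$$\alpha_N=\frac1N\widetilde\W_1(F^N_0,f_0^{\otimes N})$$
and
\begin{equation}\label{eps}
\vv_N(K)=\inf_{K_1}\Big\{\|K-K_1\|_1+\frac{1+\|K_1\|_2+\|\dv K_1\|_2}{\sqrt N}\Big\},
\end{equation}
where the infimum is over smooth vector fields with $\dv K_1\ge-\beta$. The condition $\alpha_N\to0$ is equivalent to the initial laws being $f_0$-chaotic \cite{HM}. By Lemma \ref{LC}, $\vv_N(K)\to0$ under {\bf(A1)} alone.

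\begin{thm}\label{T2}
Assume {\bf(A1)}--{\bf(A2)}, and let $F^N$ be any approximable solution. For every $T>0$ there is a constant $C$, depending only on $d,\sigma,\beta,\Lambda,\|K\|_1$ and $T$, such that
\begin{equation}\label{main}
\|F^{N,k}_t-f_t^{\otimes k}\|_{var}\le Ck\Big(\vv_N(K)+\frac{\alpha_N}{\sqrt{t\wedge1}}\Big),\qquad0<t\le T,\ \ 1\le k\le N.
\end{equation}
If $\beta=0$, there are $C,\theta>0$, depending only on $d,\sigma,\Lambda$ and $\|K\|_1$, such that
\begin{equation}\label{unif}
\sup_{t\ge1}\|F^{N,k}_t-f_t^{\otimes k}\|_{var}\le Ck\big(\vv_N(K)+\alpha_N\big)^\theta,\qquad1\le k\le N.
\end{equation}
\end{thm}

\begin{rem}\rm
(1) If $K\in L^p$ with $1<p\le2$, Lemma \ref{LC} gives $\vv_N(K)=O(N^{-a})$ for every $a<\min\{1-\frac1p,\frac1{d+2}\}$. If $K$ is also divergence free, every $a<1-\frac1p$ is allowed. The exponent $1-\frac1p$ is that of the law of large numbers for variables with $p$ moments, which also governs the rate in \cite{HYY}. We do not claim that these rates are optimal for the marginals.

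(2) The divergence may be a singular measure. For instance, $K$ may be the repulsive Coulomb kernel plus any integrable divergence free field. Neither a lower bound nor any smoothness is required of $f_0$.

(3) Integrable kernels cannot be replaced by finite measures. Let $d\ge3$ and $K^r(x)=\chi_r(x_2,\dots,x_d)\,e_1$, where $\chi_r$ is a smooth probability density supported in the ball of radius $r$ of $\T^{d-1}$. Then $\dv K^r=0$ and $\|K^r\|_1=1$. Take independent initial positions with density $f_0(x)=1+\cos2\pi x_1$. For every $r$, the solution of \eqref{MF} is $f_t(x)=(\e^{\sigma t\Delta}f_0)(x-te_1)$. The last $d-1$ coordinates of the particles are independent Brownian motions in dimension at least two, so they never meet. For fixed $N$, the force therefore vanishes on $[0,1]$ with probability tending to one as $r\to0$. Thus $F^{N,1}_{1/2}\to\e^{\sigma\Delta/2}f_0\ne f_{1/2}$, and propagation of chaos fails if $r=r_N\to0$ fast enough.
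\end{rem}

\begin{proof}
Let $K^l$ be the kernels that define $F^N$. Then $\vv_N(K^l)\le\vv_N(K)+\|K^l-K\|_1$, and the corresponding solutions of \eqref{MF} converge to $f_t$ in $L^1$ by Lemma \ref{LA}. By lower semicontinuity, it suffices to treat smooth $K$, with constants that depend on $K$ only through $\beta$ and an upper bound for $\|K\|_1$. Below, $C$ denotes such constants. \emph{When $\beta=0$, they do not depend on $T$.}

We may assume that $N\ge16$ and $\vv:=2\vv_N(K)\le1$, since otherwise the claims are trivial. Choose $K_1$ for which the expression in \eqref{eps} is at most $\vv$. Then $\|K_1\|_1\le C$ and $\|\dv K_1\|_1\le2\beta$. Averaging an optimal coupling over permutations, we realize $(X^i_0)_{i\le N}$ together with independent variables $(\bar X^i_0)_{i\le N}$ of law $f_0$, in such a way that $\E|X^i_0-\bar X^i_0|=\alpha_N$ for every $i$.

Let $b_s=K*f_s$, let $P_{s,t}$ be the semigroup of $\d Z_s=b_s(Z_s)\,\d s+\sqrt{2\sigma}\,\d W_s$, and put $w(s)=(s\wedge1)^{-1/2}$. By Lemma \ref{LA}, $\|b_s\|_\infty\le\|K\|_1\Lambda\e^{\beta s}$, and hence
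\begin{equation}\label{GE}
\|\nabla P_{s,t}\psi\|_\infty\le Cw(t-s)\|\psi\|_\infty,\qquad0\le s<t\le T.
\end{equation}
Set $M=\lfloor\sqrt N\rfloor$. For $N-M\le n\le N$, let $(X^{i,n})_{i\le n}$ be the $n$-system with all weights equal to one, started from $(X_0^i)_{i\le n}$. Define
$$\mu^n_s=\frac1n\sum_{i\le n}\delta_{X^{i,n}_s},\qquad B^{i,n}_s=\frac1N\sum_{j\le n,\ j\ne i}K(X^{i,n}_s-X^{j,n}_s)-b_s(X^{i,n}_s),$$
$$\Theta^{i,n}_t=\int_0^tw(t-s)|B^{i,n}_s|\,\d s,\qquad a_n(t)=\E\big[1\wedge\Theta^{i,n}_t\big].$$
By exchangeability, $a_n$ does not depend on $i$. We drop the superscript $n$ when it is fixed.

(1) \emph{The stopped Duhamel formula for the marginals.} Take $n=N$ and a smooth $\Phi$ on $(\T^d)^k$ with $|\Phi|\le1$, and put $\Phi_s=P_{s,t}^{\otimes k}\Phi$. Freezing the other variables in \eqref{GE} gives $|\nabla_i\Phi_s|\le Cw(t-s)$. Write $\mathbf X=(X^1,\dots,X^k)$. By It\^o's formula and the backward equation for $\Phi_s$,
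$$\d\Phi_s(\mathbf X_s)=\sum_{i\le k}B^i_s\cdot\nabla_i\Phi_s(\mathbf X_s)\,\d s+\sqrt{2\sigma}\sum_{i\le k}\nabla_i\Phi_s(\mathbf X_s)\cdot\d W^i_s.$$
Let $\tau$ be the first time $s\le t$ at which $\sum_{i\le k}\int_0^sw(t-r)|B^i_r|\,\d r=1$, and let $\tau=t$ if there is none. Then
$$|\E\Phi_\tau(\mathbf X_\tau)-\E\Phi_0(\mathbf X_0)|\le C\,\E\Big[1\wedge\sum_{i\le k}\Theta^i_t\Big]\le Cka_N(t),$$
$$|\E\Phi(\mathbf X_t)-\E\Phi_\tau(\mathbf X_\tau)|\le2\,\P\Big(\sum_{i\le k}\Theta^i_t\ge1\Big)\le2ka_N(t).$$
Moreover $\E\Phi_0(\bar X^1_0,\dots,\bar X^k_0)=f_t^{\otimes k}(\Phi)$, and this differs from $\E\Phi_0(\mathbf X_0)$ by at most $Ckw(t)\alpha_N$. Therefore
\begin{equation}\label{S1}
\|F^{N,k}_t-f_t^{\otimes k}\|_{var}\le Ck\big(a_N(t)+w(t)\alpha_N\big).
\end{equation}

(2) \emph{The stopped Duhamel formula for the empirical measure.} We claim that for every smooth scalar or vector valued $J$ and every $n\in[N-M,N]$,
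\begin{equation}\label{S2}
\E\|J*(\mu^n_t-f_t)\|_1\le\frac{C\|J\|_2}{\sqrt N}+C\|J\|_1\big(a_n(t)+w(t)\alpha_N\big).
\end{equation}
Put $\phi_s(x,z)=\big(P_{s,t}J(x-\cdot)\big)(z)$. For $p\in\{1,2\}$ and $\psi\in L^{p'}$, we have $\int\psi(x)\cdot\phi_s(x,z)\,\d x=P_{s,t}\Psi(z)$, where $\Psi(z)=\int\psi(x)\cdot J(x-z)\,\d x$ satisfies $\|\Psi\|_\infty\le\|\psi\|_{p'}\|J\|_p$. By duality and \eqref{GE}, for every $z$,
\begin{equation}\label{VG}
\|\phi_s(\cdot,z)\|_p\le\|J\|_p,\qquad\|\nabla_z\phi_s(\cdot,z)\|_p\le Cw(t-s)\|J\|_p .
\end{equation}
We now stop each particle separately. Let $\tau_i$ be the first time $s\le t$ at which $\int_0^sw(t-r)|B^i_r|\,\d r=1$, and let $\tau_i=t$ if there is none. It\^o's formula gives
\begin{equation}\label{Ito}
\phi_{\tau_i}(x,X^i_{\tau_i})-\phi_0(x,X^i_0)=\int_0^{\tau_i}B^i_s\cdot\nabla_z\phi_s(x,X^i_s)\,\d s+\mathcal M^i(x),
\end{equation}
where $\mathcal M^i(x)=\sqrt{2\sigma}\int_0^{\tau_i}\nabla_z\phi_s(x,X^i_s)\cdot\d W^i_s$. By \eqref{VG} with $p=2$ and the definition of $\tau_i$, the other terms of \eqref{Ito} are bounded in $L^2(\d x)$ by $C\|J\|_2$. Hence $\|\mathcal M^i\|_2\le C\|J\|_2$ almost surely. For fixed $x$, the variables $\mathcal M^i(x)$ are orthogonal, because the $W^i$ are independent. Since $n\ge N/2$,
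$$\E\Big\|\frac1n\sum_{i\le n}\mathcal M^i\Big\|_2\le\frac{C\|J\|_2}{\sqrt N}.$$
Next, $\phi_t(x,X^i_t)=J(x-X^i_t)$, and $\tau_i<t$ implies $\Theta^i_t\ge1$. So \eqref{Ito} and \eqref{VG} with $p=1$ give
$$\big\|J(\cdot-X^i_t)-\phi_0(\cdot,X^i_0)-\mathcal M^i\big\|_1\le C\|J\|_1\,(1\wedge\Theta^i_t).$$
Also $\E\|\phi_0(\cdot,X^i_0)-\phi_0(\cdot,\bar X^i_0)\|_1\le Cw(t)\|J\|_1\alpha_N$. Finally, the functions $\phi_0(\cdot,\bar X^i_0)$ are independent with mean $J*f_t$, so that
$$\E\Big\|\frac1n\sum_{i\le n}\phi_0(\cdot,\bar X^i_0)-J*f_t\Big\|_2\le\frac{\|J\|_2}{\sqrt n}.$$
These four bounds and $\|\cdot\|_1\le\|\cdot\|_2$ prove \eqref{S2}.

(3) \emph{Closing the estimate.} Let $N-M<n\le N$. We apply Theorem \ref{T1} to the $n$-system, with $\gamma=2\beta\Lambda\e^{\beta T}$ and, for $s<t$,
$$h_s(y,x)=w(t-s)\Big|\frac1N\sum_{j<n}K(x-y^j)-b_s(x)\Big|.$$
The left hand side of \eqref{OCC} is then $a_n(t)$, and $Y_s$ has empirical measure $\mu^{n-1}_s$. As $1-\frac{n-1}N\le N^{-1/2}\le\vv$,
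$$\|h_s(Y_s,\cdot)\|_1\le w(t-s)\Big(\|K_1*(\mu^{n-1}_s-f_s)\|_1+2\|K-K_1\|_1+\vv\|K\|_1\Big).$$
Let $J_1(z)=(\dv K_1)(-z)$. Then $q(Y_s,\cdot)=\frac{n-1}NJ_1*\mu^{n-1}_s$ and $|J_1*f_s|\le2\beta\|f_s\|_\infty\le\gamma$. Consequently
$$\|(q(Y_s,\cdot)-\gamma)^+\|_1\le\|J_1*(\mu^{n-1}_s-f_s)\|_1 .$$
By \eqref{S2} with $J=K_1$ and with $J=J_1$,
$$\E\|K_1*(\mu^{n-1}_s-f_s)\|_1+\E\|J_1*(\mu^{n-1}_s-f_s)\|_1\le C\big(\vv+a_{n-1}(s)+w(s)\alpha_N\big).$$
The last two terms of \eqref{OCC} are at most $C(1+t)\vv$, since $\|K_1\|_2^2/N\le\vv^2\le\vv$. Using $w\ge1$ and $\int_0^tw(t-s)w(s)\,\d s\le C(1+t)$, we arrive at
\begin{equation}\label{rec}
a_n(t)\le C_1(1+t)(\vv+\alpha_N)+C_1\int_0^tw(t-s)\,a_{n-1}(s)\,\d s,\qquad t\le T.
\end{equation}
Choose $\lambda\ge1$ with $C_1\int_0^\infty w(s)\e^{-\lambda s}\,\d s\le\frac12$, and let $\bar a_n=\sup_{t\le T}\e^{-\lambda t}a_n(t)$. Then \eqref{rec} gives $\bar a_n\le C_1(\vv+\alpha_N)+\frac12\bar a_{n-1}$. Since $\bar a_{N-M}\le1$ and $2^{-M}\le CN^{-1/2}\le C\vv$, iteration yields $\bar a_N\le C(\vv+\alpha_N)$. By \eqref{S1},
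\begin{equation}\label{exp}
\|F^{N,k}_t-f_t^{\otimes k}\|_{var}\le Ck\,\e^{\lambda t}\big(\vv+w(t)\alpha_N\big),\qquad0<t\le T,
\end{equation}
which proves \eqref{main}.

(4) \emph{Long time.} Let $\beta=0$. Then \eqref{exp} holds for all $t>0$ with the same $C$ and $\lambda$. Write $H(F)=\int F\log F$. The drift of \eqref{PS} is divergence free, and the logarithmic Sobolev constant of $(\T^d)^N$ does not depend on $N$. So there is $c=c(\sigma)>0$ with $H(F^N_t)\le\e^{-2ct}N\log\Lambda$. In the same way, $H(f_t)\le\e^{-2ct}\log\Lambda$. By exchangeability, $H(F^{N,k}_t)\le\frac kNH(F^N_t)$. Comparing both measures with the uniform one through Pinsker's inequality, we get
$$\|F^{N,k}_t-f_t^{\otimes k}\|_{var}\le C\sqrt k\,\e^{-ct}.$$
For $t\ge1$, the geometric mean of this bound and \eqref{exp}, with weights $\lambda/(c+\lambda)$ and $c/(c+\lambda)$, gives \eqref{unif} with $\theta=c/(c+\lambda)$.
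\end{proof}

\section{Application in the vanishing viscosity case}

The dependence of \eqref{OCC} on $\sigma$ is explicit, so the noise may vanish with $N$. Let $d=2$, let $g$ be the Green function of $\T^2$, so that $-\Delta g=\delta_0-1$, and let $K=(\partial_2g,-\partial_1g)$ be the Biot--Savart kernel. Consider the vortex system
\begin{equation}\label{VS}
\d X^i_t=\frac1N\sum_{j\ne i}m_jK(X^i_t-X^j_t)\,\d t+\sqrt{2\sigma}\,\d W^i_t,\qquad1\le i\le N,
\end{equation}
and the Euler equation
\begin{equation}\label{EU}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega .
\end{equation}
We assume the following.
\begin{enumerate}
\item[{\bf(B)}] $\omega_0\in L^\infty(\T^2)$, $\int\omega_0=0$ and $\|\omega_0\|_1=1$. The positions $X^i_0$ are independent with density $|\omega_0|$, and $m_i=\operatorname{sign}\omega_0(X^i_0)$.
\end{enumerate}
The normalization $\|\omega_0\|_1=1$ only fixes the unit of time. Given the signs, the positions are independent with densities $2\omega_0^\pm\le\Lambda:=2\|\omega_0\|_\infty$. By Lemma \ref{LD}, \eqref{VS} has a unique global strong solution.

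Let $\ell(r)=r(1+\log\frac1r)$ for $0\le r\le1$ and $\ell(r)=1$ for $r\ge1$. This function is concave and nondecreasing. Let $\chi_r$ be a standard radial mollifier supported in the ball of radius $r<1/4$. The following bounds are classical:
\begin{equation}\label{BS}
\|K(\cdot+z)-K\|_1\le C\ell(|z|),\qquad\|K*\chi_r\|_2^2\le C\log\frac1r .
\end{equation}
By Yudovich's theorem \cite{Yu,MP}, \eqref{EU} has a unique bounded solution. It satisfies $|u_t(x)-u_t(y)|\le C\ell(|x-y|)$, and $\omega_t$ is the image of $\omega_0$ under the flow of $u$.

\begin{thm}\label{T3}
Assume {\bf(B)}, and let $u^N_t=\frac1N\sum_jm_jK(\cdot-X^j_t)$. For every $T>0$ there are $C,\theta>0$, depending only on $T$ and $\|\omega_0\|_\infty$, such that for all $N\ge2$ and $\sigma\in(0,1]$,
$$\sup_{t\le T}\E\|u^N_t-u_t\|_1\le C\Big(\sqrt\sigma+\frac{\log N}{\sigma N}\Big)^\theta .$$
In particular, $u^N$ converges to $u$ whenever $\sigma_N\to0$ and $\sigma_NN/\log N\to\infty$.
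\end{thm}

\begin{rem}\rm
Vortices of both signs are treated at fixed viscosity in \cite{FHM,Wy}. Without viscosity, convergence to Yudovich solutions is proved in \cite{Ro} for vortices of one sign, and \cite{Ha} treats well separated initial configurations. Here there are both signs, independent initial positions, no cutoff, and only bounded vorticity. Our argument does not reach $\sigma=0$.
\end{rem}

\begin{proof}
Put $\eta=\sqrt\sigma+\frac{\log N}{\sigma N}$, and note that $\eta\ge(N^{-1}\log N)^{1/3}$. Since $\|u^N_t-u_t\|_1\le2\|K\|_1$, we may assume that $\eta\le1$ and $N\ge16$. By Lemma \ref{LD}, it suffices to prove the estimate for the system driven by $\widetilde K=K*\chi_r$, uniformly in $r\le1/N$. Let $K_1=K*\chi_{1/N}$. Both $\widetilde K$ and $K_1$ are smooth and divergence free, and by \eqref{BS},
\begin{equation}\label{K1}
\|\widetilde K-K\|_1+\|K_1-K\|_1+\frac{\|K_1\|_2^2}N\le\frac{C\log N}N .
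\end{equation}
Let $\bar X^i$ be the trajectory of $u$ started from $X^i_0$. With $M=\lfloor\sqrt N\rfloor$ and $N-M\le n\le N$, let $(X^{i,n})_{i\le n}$ be the $n$-system with kernel $\widetilde K$, and put
$$d_n(t)=\E|X^{i,n}_t-\bar X^i_t|,\qquad v_n(t)=\E\Big\|\frac1N\sum_{j\le n}m_jK(\cdot-X^{j,n}_t)-u_t\Big\|_1 .$$
Again $d_n$ does not depend on $i$.

(1) The fields $m_jK(\cdot-\bar X^j_t)$ are independent with mean $u_t$. Splitting $K=K_1+(K-K_1)$, we see that the expected $L^1$ distance between their average over $j\le n$ and $u_t$ is at most $n^{-1/2}\|K_1\|_2+2\|K-K_1\|_1\le C\eta$. Replacing $1/n$ by $1/N$ costs at most $CN^{-1/2}$. By \eqref{BS} and Jensen's inequality,
\begin{equation}\label{vn}
v_n(t)\le C\ell(d_n(t))+C\eta .
\end{equation}

(2) Let $n>N-M$ and
$$h_s(y,x)=\Big|\frac1N\sum_{j<n}m_j\widetilde K(x-y^j)-u_s(x)\Big|.$$
Distances on $\T^2$ are less than one, so the equations for $X^{n,n}$ and $\bar X^n$ give
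$$|X^{n,n}_t-\bar X^n_t|\le1\wedge\int_0^th_s(X^{1,n}_s,\dots,X^{n,n}_s)\,\d s+C\int_0^t\ell(|X^{n,n}_s-\bar X^n_s|)\,\d s+\sqrt{2\sigma}\,|W^n_t| .$$
Apply Theorem \ref{T1} conditionally on the signs, with $\beta=\gamma=0$, and then average over the signs. By \eqref{K1}, the first term on the right has expectation at most $C\int_0^tv_{n-1}(s)\,\d s+C\eta$. With \eqref{vn}, we obtain a constant $C_1\ge1$ such that
\begin{equation}\label{dn}
d_n(t)\le C_1\eta+C_1\int_0^t\big\{\ell(d_n(s))+\ell(d_{n-1}(s))\big\}\,\d s,\qquad t\le T.
\end{equation}

(3) Let $z$ solve $z(t)=C_1\eta+2C_1\int_0^t\ell(z(s))\,\d s$. As long as $z<1$, the function $1+\log\frac1z$ decays exponentially at rate $2C_1$. Hence $1\wedge z\le\e\,(C_1\eta)^{\theta_0}$ on $[0,T]$, with $\theta_0=\e^{-2C_1T}$. Since $z\ge1/N$, concavity gives $\ell(\rho)\le\ell(z)+(\rho-z)^+\log N$ for all $\rho\ge0$. So, by \eqref{dn}, the functions $e_n=(d_n-z)^+$ satisfy
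$$e_n(t)\le C_1\log N\int_0^t\big(e_n(s)+e_{n-1}(s)\big)\,\d s .$$
For $\bar e_n=\sup_{t\le T}N^{-3C_1t}e_n(t)$ this gives $\bar e_n\le\frac13(\bar e_n+\bar e_{n-1})$, that is, $\bar e_n\le\frac12\bar e_{n-1}$. Therefore $e_N\le N^{3C_1T}2^{-M}\le C\eta$, and $d_N\le C\eta^{\theta_0}$ on $[0,T]$. As $\ell(\rho)\le2\sqrt\rho$, the theorem follows from \eqref{vn} with $\theta=\theta_0/2$.
\end{proof}

\appendix
\section{Appendix}

The first lemma collects standard facts about the limit equation and the decoupled semigroup.

\begin{lem}\label{LA}
(1) Let $b$ be bounded, continuous in time and smooth in space, and let $P_{s,t}$ be the semigroup of $\d Z_s=b_s(Z_s)\,\d s+\sqrt{2\sigma}\,\d W_s$. Then
$$\|\nabla P_{s,t}\psi\|_\infty\le C\big((t-s)\wedge1\big)^{-1/2}\|\psi\|_\infty,$$
where $C$ depends only on $d$, $\sigma$ and $\|b\|_\infty$.

(2) Assume {\bf(A1)}, and let $f_0\le\Lambda$ be a probability density. Then \eqref{MF} has a unique weak solution that is bounded on finite time intervals. It is a probability density with $f_t\le\Lambda\e^{\beta t}$. If $K^l\to K$ in $L^1$ and $\dv K^l\ge-\beta$, the corresponding solutions converge to $f_t$ in $L^1$ for every $t$.
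\end{lem}

\begin{proof}
(1) For smooth $\psi$, the function $\psi_s=P_{s,t}\psi$ satisfies
$$\psi_s=\e^{\sigma(t-s)\Delta}\psi+\int_s^t\e^{\sigma(r-s)\Delta}(b_r\cdot\nabla\psi_r)\,\d r .$$
Hence
$$\|\nabla\psi_s\|_\infty\le C(t-s)^{-1/2}\|\psi\|_\infty+C\|b\|_\infty\int_s^t(r-s)^{-1/2}\|\nabla\psi_r\|_\infty\,\d r .$$
The singular Gronwall lemma gives the claim for $t-s\le1$. For $t-s>1$, write $P_{s,t}=P_{s,s+1}P_{s+1,t}$. General $\psi$ follow by approximation.

(2) For smooth $K$, existence is classical \cite{Sz}. The bound follows from the maximum principle, because $\dv(K*f_t)\ge-\beta$. A bounded weak solution satisfies
$$f_t=\e^{\sigma t\Delta}f_0-\int_0^t\dv\e^{\sigma(t-s)\Delta}\big(f_s\,(K*f_s)\big)\,\d s .$$
So two bounded solutions $f,f'$ with kernels $K,K'$ and the same initial value satisfy
$$\|f_t-f'_t\|_1\le C\int_0^t(t-s)^{-1/2}\big(\|f_s-f'_s\|_1+\|K-K'\|_1\big)\,\d s,$$
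where $C$ depends on $\|K\|_1$ and on the bounds for $f,f'$. This gives uniqueness and stability. Applied to mollifications of $K$, it also gives existence.
\end{proof}

\begin{lem}\label{LB}
Assume {\bf(A1)}--{\bf(A2)}. Every sequence of smooth kernels $K^l\to K$ in $L^1$ with $\dv K^l\ge-\beta$ has a subsequence along which the laws of the particle system converge weakly for all $t$. The limit is a weak solution of the forward equation of \eqref{PS} and is bounded on finite time intervals.
\end{lem}

\begin{proof}
The densities are at most $(\Lambda\e^{\beta t})^N$, and the drifts converge in $L^1((\T^d)^N)$. So the integral of any smooth test function is Lipschitz on finite time intervals, uniformly in $l$. The Arzel\`a--Ascoli theorem and a diagonal argument give a subsequence that converges weakly-$*$ in $L^\infty$ for every $t$. Together with the strong convergence of the drifts, this allows us to pass to the limit in the weak formulation.
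\end{proof}

The next lemma estimates the quantity \eqref{eps}.

\begin{lem}\label{LC}
Under {\bf(A1)}, $\vv_N(K)\to0$. If moreover $K\in L^p$ with $1<p\le2$, then $\vv_N(K)=O(N^{-a})$ for every $a<\min\{1-\frac1p,\frac1{d+2}\}$, and for every $a<1-\frac1p$ when $\beta=0$.
\end{lem}

\begin{proof}
Let $\chi_r$ be a standard mollifier. The field $K_1=K*\chi_r$ is admissible in \eqref{eps}. Letting $N\to\infty$ and then $r\to0$ proves the first claim.

Now let $K\in L^p$. Let $\Pi$ be the Leray projection onto divergence free fields, which is bounded on $L^s$ for $1<s<\infty$. Then $K=\Pi K+K'$ with $K'=-\nabla g*\dv K$, where $g$ is the Green function of $\T^d$. The first bound of \eqref{BS} holds for $\nabla g$ in every dimension, and $\dv K$ has mass at most $2\beta$. Therefore
$$\|K'-K'*\chi_r\|_1\le C\beta\ell(r),\qquad\|K'*\chi_r\|_2+\|\dv K'*\chi_r\|_2\le C\beta r^{-d/2}.$$
For $R>0$ and $1<s<p$,
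$$\|\Pi(K1_{\{|K|\le R\}})\|_2\le CR^{1-p/2},\qquad\|\Pi(K1_{\{|K|>R\}})\|_1\le C_sR^{1-p/s}.$$
Take $K_1=\Pi(K1_{\{|K|\le R\}})*\chi_\rho+K'*\chi_r$. Then $\dv K_1=(\dv K)*\chi_r\ge-\beta$. Choosing $R=N^{1/p}$ and $r=N^{-1/(d+2)}$, and letting $\rho\to0$, we get
$$\vv_N(K)\le C_sN^{\frac1p-\frac1s}+C\beta N^{-\frac1{d+2}}\log N .$$
It remains to take $s$ close to $1$.
\end{proof}

Finally, we show that the vortices in Section 4 do not collide. In the plane this is due to Osada \cite{Os1}. We include a proof for the torus.

\begin{lem}\label{LD}
Under {\bf(B)}, \eqref{VS} has a unique global strong solution. For fixed $N$ and $T$, it coincides on $[0,T]$ with the solution for the kernel $K*\chi_r$, with probability tending to one as $r\to0$.
\end{lem}

\begin{proof}
Let $g_r=g*\chi_r$ and $K^r=K*\chi_r$. Since $\Delta g=1$ away from the origin and $\chi_r$ is radial, $g_r-g$ is constant on $\{|x|>r\}$. So $K^r=K$ there. It is thus enough to show that, in the system with kernel $K^r$, the first time $\tau$ at which $|X^1-X^2|\le r$ satisfies $\P(\tau\le T)\to0$.

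Given the signs, the density of this system is at most $\Lambda^N$ at all times. Apply It\^o's formula to $g_r(X^1-X^2)$. The interaction between the two vortices does not contribute, because $K^r$ is odd and $K^r\cdot\nabla g_r=0$. We have $\Delta g_r\le1$. Each term involving a third vortex has expected absolute value at most $N^{-1}\Lambda^N\|\nabla g\|_1^2$. Hence
$$\E\,g_r(X^1_{\tau\wedge T}-X^2_{\tau\wedge T})\le\Lambda^N\|g\|_1+2\sigma T+2T\Lambda^N\|\nabla g\|_1^2 .$$
Now $g_r\ge-C$ everywhere, and $g_r\ge\frac1{2\pi}\log\frac1r-C$ on $\{|x|\le r\}$. Therefore $\P(\tau\le T)\to0$ as $r\to0$.
\end{proof}

\end{document}
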